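\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ee}{\mathbf e}
\newcommand{\Zp}{\mathcal Z}
\newcommand{\Ztop}[1]{\mathcal Z_{\mathrm{top}}^{(#1)}}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\title{Failure of the holomorphy conjecture for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $f$ be a polynomial in $n$ variables with integer coefficients, vanishing at the origin. Let $K$ be a finite extension of $\QQ_p$, with valuation ring $R$, uniformizer $\varpi$ and residue field $\FF_q$, and write $\ac y=y\varpi^{-\ord y}$. To a character $\omega$ of $R^\times$ one attaches {\em Igusa's zeta function}
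$$
\Zp(s,\omega)=\int_{R^n}\omega(\ac f)\,|f|^s\,|dx|,
$$
which is a rational function of $q^{-s}$. Integrating only over $(\varpi R)^n$ gives its local version $\Zp_0(s,\omega)$. Denef's {\em holomorphy conjecture} (\cite[Conjecture 4.4.2]{D1}, \cite{D2}) concerns an integer $d$ which divides the order of no eigenvalue of the local monodromy of $f$, at any complex point of $f=0$. It predicts that, apart from finitely many completions $K$ of a given number field, $\Zp(s,\omega)$ has no poles when $\omega$ has order $d$.
\par
The conjecture has a topological counterpart. Take an embedded resolution $\pi$ of the complex germ of $f$ at the origin. Let $E_i$ be the components of the total transform, and let $N_i$ and $\nu_i-1$ be the orders of $\pi^*f$ and $\pi^*dx$ along $E_i$. Let $E_I^\circ$ be the set of points of $\pi^{-1}(0)$ which lie on $E_i$ exactly when $i\in I$. Denef and Loeser \cite{DL} showed that
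$$
\Ztop{d}(s)=\sum_{I\,:\ d\mid N_i\text{ for all }i\in I}\chi(E_I^\circ)\prod_{i\in I}\frac1{N_is+\nu_i}
$$
is independent of $\pi$. Under the same hypothesis on $d$, this {\em twisted topological zeta function} is likewise predicted to have no poles.
\par
In this article we disprove both forms of the conjecture in three variables. The surface defined by
$$
f=(x^2+y^3+z^5)^2+z^{11}+yz^{10}+y^{12}
$$
is singular only at the origin and has no monodromy eigenvalue of order divisible by $22$. Nevertheless
$$
\Ztop{22}(s)=-\frac{1}{(11s+6)(33s+17)},
$$
and the same two poles occur in $\Zp(s,\omega)$ for every character of order $22$ whenever $p$ is large. More generally, for {\em every even $d>2$} we construct an isolated surface singularity which violates both forms of the conjecture. From these we obtain isolated counterexamples to the $p$-adic form in every number of variables $n\geq3$.
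\par
The number of variables cannot be lowered, since Veys \cite{V} proved the conjecture for curves. For surfaces it was known for homogeneous polynomials \cite{RV}, for surfaces general for a toric idealistic cluster \cite{LV} (in the topological form), and for Newton nondegenerate singularities \cite{CIL}. The work closest to ours concerns suspensions. Denef and Veys \cite{DV} showed that the conjecture passes from $g$ to $g+w^k$ when $k\geq3$, but for $k=2$ they needed an extra hypothesis. Artal Bartolo, Gonz\'alez P\'erez, Gonz\'alez Villa and Le\'on Cardenal \cite{AGGL} recently settled the remaining case when $g$ defines a plane curve, using special properties of the multiplicities in its resolution; they also proved the topological form for L\^e--Yomdin surfaces. Our examples exploit the same exceptional exponent $k=2$, with $g$ now living on a singular surface rather than on the plane.
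\par
Section \ref{toric} contains two lemmas which express the monodromy and the zeta functions as sums over cones. Section \ref{family} introduces our surfaces and determines which cones matter. The main theorem is stated and proved in section \ref{main}, and the short section \ref{higher} treats more variables.


\section{Toric lemmas}\label{toric}

Our polynomials are degenerate with respect to their Newton polyhedra, but they become nondegenerate after a new coordinate is adjoined. This device goes back at least to Goldin and Teissier \cite{GT}. The two lemmas below are versions of standard formulas; compare \cite{O} for the monodromy, \cite[\S5]{DL} for the topological zeta function, and \cite{DH,ZG} for the $p$-adic integral. We prove them in the form we need.
\par
Fix coprime odd integers $a,b\geq3$ and put
$$
P=x^2+y^a+z^b,\qquad Q=P-w.
$$
We identify affine $3$-space with the hypersurface $M=\{Q=0\}$ in affine $4$-space. Let $F\in\ZZ[x,y,z,w]$ vanish at the origin and be divisible by none of the four variables, and let $f=F(x,y,z,P)$ be its restriction to $M$. For a weight vector $v=(X,Y,Z,W)\in\RR_{\geq0}^4$, let $Q_v$ and $F_v$ be the sums of the terms of least weight, and set
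$$
N(v)=\ord_vF,\qquad \nu(v)=X+Y+Z+W-\ord_vQ.
$$
On the coordinate vectors $\ee_x,\ee_y,\ee_z,\ee_w$ we have $N=0$ and $\nu=1$.
\par
Partition the open orthant $\RR_{>0}^4$ according to the pair $(Q_v,F_v)$. A class $\kappa$ for which $Q_v$ is not a monomial will be called a {\em cell}, and its initial forms will be written $Q_\kappa$ and $F_\kappa$. Let $\Lambda_\kappa$ be the lattice of those $u\in\ZZ^4$ for which both $Q_\kappa$ and $F_\kappa$ are $u$-homogeneous. The cell is an open cone in $\Lambda_\kappa\otimes\RR$, of dimension at most $3$, and $N$ and $\nu$ are linear on its closure. The linear extension of $N$ sends $u\in\Lambda_\kappa$ to the $u$-degree of $F_\kappa$; let $n_\kappa$ be the positive generator of its image. Let $\TT_\kappa\subset(\CC^*)^4$ be the subtorus with cocharacter lattice $\Lambda_\kappa$, and put
$$
U_\kappa=\{\xi\in(\CC^*)^4: Q_\kappa(\xi)=0,\ F_\kappa(\xi)\neq0\},\qquad \chi_\kappa=\chi(U_\kappa/\TT_\kappa).
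$$
\par
Since each term of $Q$ involves its own variable, $dQ_\kappa$ never vanishes on $(\CC^*)^4$. We say that $F$ is {\em nondegenerate on $M$} if, for every cell, $dQ_\kappa\wedge dF_\kappa$ is nonzero at all points of $(\CC^*)^4$ where $Q_\kappa=F_\kappa=0$. In that case the same is true modulo all but finitely many primes.

\begin{lemma}\label{complex}
Suppose that $F$ is nondegenerate on $M$, and let $\Phi$ be the Milnor fiber of $f$ at the origin.
\begin{enumerate}
\item
For a root of unity $\lambda$, the dimensions of the generalized $\lambda$-eigenspaces of the monodromy satisfy
$$
\sum_j(-1)^j\dim H^j(\Phi;\CC)_\lambda=\sum_\kappa\chi_\kappa.
$$
The sum on the right is over those cells with $\lambda^{n_\kappa}=1$ whose closure contains $\dim\kappa-1$ of the coordinate vectors.
\item
For $d>1$ and $s\geq0$,
$$
\Ztop{d}(s)=\sum_{\kappa\,:\ d\mid n_\kappa}\chi_\kappa\int_\kappa e^{-N(v)s-\nu(v)}\,dv,
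$$
where $dv$ gives covolume $1$ to $\Lambda_\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a two-dimensional face of the orthant, $\ord_vQ$ vanishes identically, and $N$ either vanishes identically or is positive in the interior. Choose a regular fan $\Sigma$ which refines the dual fans of $Q$ and $F$ and does not subdivide the two-dimensional faces on which $N$ vanishes. Let $\pi:\widetilde M\to M$ be the strict transform of $M$ under the corresponding toric modification.
\par
Every point of $M$ other than the origin has at most two vanishing coordinates. If a two-dimensional face has been subdivided, then $F$ vanishes on the corresponding coordinate plane. Thus $\pi$ is an isomorphism off $f=0$. By nondegeneracy \cite{Kh,O}, near $\pi^{-1}(0)$ the variety $\widetilde M$ is smooth, and the strict transform of $f=0$ is reduced and forms a normal crossings divisor together with the toric divisors. The divisor of a ray with primitive generator $u$ has numerical data $N(u)$ and $\nu(u)$; for the latter, note that $dx\,dy\,dz$ is up to sign the residue of $dx\,dy\,dz\,dw/Q$. In the interior of a three-dimensional face of the orthant $Q_v$ is a monomial, so rays there give divisors missing $\widetilde M$. Hence each toric divisor meeting $\widetilde M$ either has $N>0$ or belongs to a coordinate vector.
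\par
The fiber $\pi^{-1}(0)$ is the union of the intersections of $\widetilde M$ with the orbits of those cones $\tau\in\Sigma$ whose relative interior lies in some cell $\kappa$. After the strict transform of $f=0$ is removed, such an intersection is a principal bundle over $U_\kappa/\TT_\kappa$ under a torus of dimension $\dim\kappa-\dim\tau$. Its Euler characteristic is therefore zero unless $\dim\tau=\dim\kappa$. In that case it equals $\chi_\kappa$, and the generators of $\tau$ form a basis of $\Lambda_\kappa$.
\par
A'Campo's formula \cite{AC} says that the left side of (1) is the sum of $\chi(E_{\{i\}}^\circ)$ over the components with $\lambda^{N_i}=1$. So we must count the cones $\tau$ as above, with $\dim\tau=\dim\kappa$, all but one of whose generators are coordinate vectors. If such a cone exists, then $\overline\kappa$ contains $\dim\kappa-1$ coordinate vectors. Conversely, suppose that $\overline\kappa$ contains this many. They span the facet $\{N=0\}$ of $\overline\kappa$, which is a cone of $\Sigma$. Exactly one cone $\tau\subset\overline\kappa$ of full dimension contains this facet, and its remaining generator $u$ has $N(u)=n_\kappa$. This proves (1).
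\par
In the definition of $\Ztop{d}$, the strict transform plays no part, since it has multiplicity $1$. We may refine the strata using the coordinate divisors, since for these $d$ divides $N=0$ and $Ns+\nu=1$. A cone $\tau$ of full dimension in $\kappa$ is then admitted exactly when $d\mid n_\kappa$. Its factor $\prod(N(u)s+\nu(u))^{-1}$ is the integral of $e^{-Ns-\nu}$ over $\tau$. Summing over $\tau$ gives (2).
\end{proof}

We extend characters of $\FF_q^\times$ to $\FF_q$ by the value $0$ at $0$.

\begin{lemma}\label{padic}
Suppose that $F$ is nondegenerate on $M$ and that $p$ is sufficiently large. Let $\omega$ be a nontrivial character of $\FF_q^\times$, regarded as a character of $R^\times$. Then for $\operatorname{Re}s>0$,
$$
\Zp_0(s,\omega)=q^{-3}\sum_{v\in\ZZ_{>0}^4}q^{-N(v)s-\nu(v)}S(v),
\qquad
S(v)=\sum_{\substack{\xi\in(\FF_q^\times)^4\\ Q_v(\xi)=0}}\omega(F_v(\xi)).
$$
Moreover $S(v)=0$ unless $v$ lies in a cell for which $n_\kappa$ is divisible by the order of $\omega$.
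\end{lemma}

\begin{proof}
We integrate over the points of $M$ in $(\varpi R)^4$, with the measure $|dx\,dy\,dz\,dw/dQ|$. Discard the null set where some coordinate vanishes, and sort the remaining points by the vector $v$ of valuations of their coordinates. Rescale the coordinates to make them units, and write $Q=\varpi^{\ord_vQ}Q'$ and $F=\varpi^{N(v)}F'$. Then $Q'$ and $F'$ reduce to $Q_v$ and $F_v$, and the measure acquires the factor $q^{-\nu(v)}$.
\par
By Hensel's lemma, the points of $Q'=0$ over a given zero $\xi$ of $Q_v$ form a polydisc of measure $q^{-3}$. If $F_v(\xi)\neq0$, the integrand on it has the constant value $q^{-N(v)s}\omega(F_v(\xi))$. If $F_v(\xi)=0$, then by nondegeneracy $F'$ is one of the coordinates on the polydisc, and the integral vanishes because $\omega$ is nontrivial. This proves the formula.
\par
If $Q_v$ is a monomial, the sum $S(v)$ is empty. If $v\in\kappa$, choose $u\in\Lambda_\kappa$ with $N(u)=n_\kappa$. Translating $\xi$ by $t^u$ shows that $S(v)=\omega(t)^{n_\kappa}S(v)$ for every $t\in\FF_q^\times$.
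\end{proof}


\section{A family of surfaces}\label{family}

Let $d>2$ be an even integer. We choose integers $a$, $b$, $k$ and $\epsilon$ subject to these conditions:
\begin{itemize}
\item[(i)]
$d$ divides $2k$ but not $k$;
\item[(ii)]
$\epsilon\in\{0,1\}$, and $k-\epsilon$ is odd;
\item[(iii)]
$a$ and $b$ are odd and coprime, $3\leq a<b$, and $d$ does not divide $2a(2b+\epsilon)$;
\item[(iv)]
$k>2b+\epsilon$.
\end{itemize}
Such a choice is always possible. Condition (i) says that $k$ is an odd multiple of $d/2$. If $4\mid d$, then $\epsilon=1$ and the divisibility condition in (iii) holds automatically. Otherwise $\epsilon=0$ and $d$ has an odd prime factor, and it suffices to take $a$ and $b$ prime to this factor. Finally we take $k$ large.
\par
For a nonzero integer $c$, put
$$
g=z^k+yz^{k-1}+y^{k+1},\qquad F=z^\epsilon w^2+cg,
$$
so that
\begin{equation}\label{deff}
f=z^\epsilon(x^2+y^a+z^b)^2+c\,(z^k+yz^{k-1}+y^{k+1}).
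\end{equation}

\begin{lemma}\label{isolated}
For all but finitely many $c$, the origin is the only singular point of the surface $f=0$ in $\CC^3$.
\end{lemma}

\begin{proof}
A singular point with $g\neq0$ is a critical point of $z^\epsilon P^2/g$ with critical value $-c$, and there are only finitely many critical values. So consider a singular point with $g=0$. There $z^\epsilon P=0$.
\par
If $\epsilon=1$ and $z=0$, then $y=0$ and $\partial f/\partial z=x^4$, so the point is the origin. If $P=0$, then $df=c\,dg$, so that
$$
g=y\,\partial g/\partial y=z\,\partial g/\partial z=0.
$$
These are three linear equations of determinant $1$ in the three monomials of $g$. Hence $y=z=0$, and then $x=0$.
\end{proof}

We call a cell {\em resonant} if $d\mid n_\kappa$. By the lemmas of section \ref{toric}, only these cells affect the conjecture. They are described by the two vectors
$$
\rho=(ab,\ 2b,\ 2a,\ a(k-\epsilon)),\qquad \sigma=(a,\ 2,\ 2,\ k-\epsilon).
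$$

\begin{lemma}\label{cells}
The polynomial $F$ is nondegenerate on $M$. There are exactly eight resonant cells, listed in the following table. The last column is the index in $\Lambda_\kappa$ of the lattice spanned by the given generators.
$$
\begin{array}{l|c|r|c}
\text{generators of }\overline\kappa & n_\kappa & \chi_\kappa & \text{index}\\ \hline
\rho & 2ak & 2 & 1\\
\rho,\ \ee_w & 2ak & -1 & 1\\
\rho,\ \ee_x & 2ak & -1 & 1\\ \hline
\sigma & 2k & 2 & 1\\
\sigma,\ \ee_w & 2k & -1 & 1\\
\rho,\ \ee_y & 2k & -2 & a\\
\rho,\ \ee_y,\ \ee_w & 2k & 1 & a\\ \hline
\rho,\ \sigma & 2k & -1 & b-a
\end{array}
$$
\end{lemma}

\begin{proof}
Let $v=(X,Y,Z,W)$ lie in a cell $\kappa$. If $Y>Z$ then $g_v=z^k$, and if $Y=Z$ then $g_v=z^k+yz^{k-1}$. If $Y<Z$ then $g_v$ is $yz^{k-1}$ or $y^{k+1}$ or their sum. Whenever $Y\leq Z$ we have $aY<bZ$, so that $z$ does not occur in $Q_v$.
\par
We first make an observation:
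\begin{itemize}
\item[($*$)]
If $w$ occurs in $Q_v$ and $F_v\neq z^\epsilon w^2$, then $\epsilon=1$, the form $F_v$ is $cy^{k+1}$ or $zw^2+cy^{k+1}$, and $z$ does not occur in $Q_v$.
\end{itemize}
Indeed, here $W\leq aY$ and $W\leq bZ$. By (iv), the weight of $z^\epsilon w^2$ is at most $(k-1)Z$, which is less than the weights of $z^k$ and $yz^{k-1}$. So $y^{k+1}$ occurs in $F_v$, and
$$
(k+1)Y\leq\epsilon Z+2W\leq(k-1)Z.
$$
In particular $Y<Z$. If $\epsilon$ were $0$, we would get $(k+1)Y\leq2aY$, contrary to (iv).
\par
To check nondegeneracy we may assume that $F_v$ is not a monomial. If $w$ occurs in $Q_v$, then by ($*$) we have $\partial F_v/\partial z\neq0=\partial Q_v/\partial z$ on the torus. If $w$ occurs in $F_v$ but not in $Q_v$, the same holds with $w$ in place of $z$. If it occurs in neither, then $F_v=cg_v$ is a binomial in $y$ and $z$ with smooth zero set in the torus, while $Y\leq Z$ and $Q_v=x^2+y^a$. In each case $dQ_v\wedge dF_v\neq0$ where required.
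\par
Next we show that $\kappa$ is not resonant unless $z^k$ occurs in $F_v$. There are three cases, and in each we exhibit a vector $u\in\Lambda_\kappa$ with $d\nmid N(u)$.
\begin{itemize}
\item
If $F_v=z^\epsilon w^2$, take $u=(ab,\ 2b,\ 2a,\ 2ab)$. Then $N(u)=2a(2b+\epsilon)$.
\item
In the situation of ($*$), take $u=(a,\ 2,\ 2(k+1)-4a,\ 2a)$. Then $N(u)=2(k+1)$.
\item
In the remaining case $w$ does not occur in $Q_v$, and some term of $g$ occurs in $F_v$ although $z^k$ does not. Thus $Y<Z$ and $Q_v=x^2+y^a$. Take
$$
u=(a(k-1),\ 2(k-1),\ 2k,\ k^2-1-\epsilon k).
$$
Each of $z^\epsilon w^2$, $yz^{k-1}$ and $y^{k+1}$ has $u$-degree $2(k^2-1)$, so this is $N(u)$.
\end{itemize}
The first value is not divisible by $d$, by (iii). The other two are congruent to $\pm2$ modulo $d$, by (i), and $d>2$.
\par
Now $z^k$ occurs in $F_v$ exactly when $Y\geq Z$ and $W\geq(k-\epsilon)Z/2$. Then $N(v)=kZ$, and $W>bZ$ by (iv), so that $Q_v=P_v$. As this is not a monomial, $(X,Y,Z)$ lies in one of five cones:
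\begin{equation}\label{five}
\begin{array}{ll}
C_1: & 2X=aY=bZ,\\
C_2: & aY=bZ<2X,\\
C_3: & 2X=bZ<aY,\\
C_4: & 2X=aY<bZ,\quad Y>Z,\\
C_5: & 2X=aY,\quad Y=Z.
\end{array}
\end{equation}
Over each $C_j$ there lie two cells: a {\em lower} cell, where $W=(k-\epsilon)Z/2$ and $F_v=z^\epsilon w^2+cg_v$, and an {\em upper} cell, where $W$ is larger and $F_v=cg_v$. The closures of the lower cells are
$$
\langle\rho\rangle,\quad\langle\rho,\ee_x\rangle,\quad\langle\rho,\ee_y\rangle,\quad\langle\rho,\sigma\rangle,\quad\langle\sigma\rangle,
$$
and those of the upper cells are obtained by adjoining $\ee_w$.
\par
On the lattice in the linear span of $C_j$, the coordinate $Z$ runs through the multiples of
\begin{equation}\label{zvalues}
2a,\quad a,\quad 2,\quad 1,\quad 2
\end{equation}
respectively. For the upper cells, $n_\kappa$ is $k$ times this number. Since $a$ is odd, (i) shows that the upper cells over $C_2$ and $C_4$ are not resonant, while the other three are. On the lattice of a lower cell $Z$ must in addition be even, by (ii). So the lower cells have $n_\kappa=2ak,\,2ak,\,2k,\,2k,\,2k$, and all are resonant.
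\par
To find $\chi_\kappa$, let $B_j$ be the quotient of $\{P_v=0\}\subset(\CC^*)^3$ by the torus belonging to $C_j$. The quotient of $(\CC^*)^3$ by the torus of $C_1$ has coordinates $x^2/z^b$ and $y^a/z^b$, so $B_1$ is a projective line with three punctures. Each of $B_2,B_3,B_4$ is a point, since $2,a,b$ are pairwise coprime. The curve $B_5$ is a copy of $\CC^*$ with coordinate $y/z$, and $g_v$ vanishes at one of its points. Thus the sets $B_j\cap\{g_v\neq0\}$ have Euler characteristics
$$
-1,\quad 1,\quad 1,\quad 1,\quad -1,
$$
and these are the values of $\chi_\kappa$ for the upper cells.
\par
For a lower cell, $U_\kappa/\TT_\kappa$ maps to $B_j$. The fiber over the zero of $g_v$ in $B_5$ is $\CC^*$. Over a point where $g_v\neq0$, the fiber is the set of $w\in\CC^*$ with $z^\epsilon w^2+cg_v\neq0$ if the corresponding number in (\ref{zvalues}) is even. If that number is odd, then $\TT_\kappa$ is a double cover of the torus of $C_j$, and the fiber is the quotient of this set by $w\mapsto-w$. The Euler characteristics of these fibers are $-2$ and $-1$. Hence the lower cells have $\chi_\kappa=2,\,-1,\,-2,\,-1,\,2$.
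\par
It remains to compute the indices. The vectors $\rho$ and $\sigma$ are primitive, and $\rho,\ee_x$ is a basis of the lattice of its cell. The lattice of $\langle\rho,\ee_y\rangle$ has basis $(b,0,2,k-\epsilon)$, $\ee_y$, in which $\rho=(a,2b)$. The lattice of $\langle\rho,\sigma\rangle$ has basis $(a,2,0,0)$, $(0,0,2,k-\epsilon)$, in which $\rho=(b,a)$ and $\sigma=(1,1)$. The lattice of each resonant upper cell is the direct sum of $\ZZ\ee_w$ and the lattice of the lower cell beneath it.
\end{proof}


\section{Poles without eigenvalues}\label{main}

Keep the notation of section \ref{family}, and take $c$ so that the conclusion of Lemma \ref{isolated} holds. The values of $Ns+\nu$ at $\rho$ and $\sigma$ are
$$
\ell_\rho=2aks+a(k-\epsilon+2)-(a-2)b,\qquad
\ell_\sigma=2ks+(k-\epsilon+2)-(a-2).
$$
Note that
\begin{equation}\label{difference}
a\ell_\sigma-\ell_\rho=(a-2)(b-a)\neq0,
\end{equation}
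so these two linear functions of $s$ have different zeros.

\begin{theorem}\label{mainthm}
For every even integer $d>2$, the polynomial (\ref{deff}) has the following properties.
\begin{enumerate}
\item
No eigenvalue of the local monodromy of $f$, at any complex point of $f=0$, has order divisible by $d$.
\item
$$
\Ztop{d}(s)=-\frac{(a-1)(b-a)}{\ell_\rho\,\ell_\sigma}.
$$
\item
If $p$ is sufficiently large, then for every finite extension $K$ of $\QQ_p$ and every character $\omega$ of $R^\times$ of order $d$, both $\Zp_0(s,\omega)$ and $\Zp(s,\omega)$ have poles at the zero of $\ell_\rho$ and at the zero of $\ell_\sigma$.
\end{enumerate}
\end{theorem}

Characters of order $d$ exist over $\QQ_p$ for every prime $p\equiv1\pmod d$, and there are infinitely many such primes. So the theorem disproves both forms of the holomorphy conjecture.
\par
It may help to say where the discrepancy comes from. Close to the surface $S=\{P=0\}$, and apart from the factor $z^\epsilon$, the function $f$ is the suspension by $w^2$ of the restriction of $cg$ to $S$. The vector $\rho$ corresponds to the central curve in a resolution of $S$, and $\sigma$ to a curve on one of its arms. The strict transform of $g$ leaves from this arm, yet $g$ vanishes to higher order on the central curve. Consequently two pieces of the Milnor fiber have the same multiplicity $2k$ and opposite Euler characteristics, and they cancel in the monodromy. Their ratios $\nu/N$ are different, however, and so they cannot cancel in a zeta function. The part of the Milnor fiber away from $S$ is governed by $z^\epsilon P^2$, and condition (iii) keeps it from interfering.

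\begin{proof}
At a smooth point of $f=0$ the only eigenvalue is $1$. At the origin the singularity is isolated, so the reduced cohomology of $\Phi$ is concentrated in degree $2$ \cite{M}. Let $\lambda$ be a root of unity whose order is divisible by $d$. Then Lemma \ref{complex}(1) computes its multiplicity as an eigenvalue, and every cell with $\lambda^{n_\kappa}=1$ is resonant. The first seven cells in Lemma \ref{cells} satisfy the condition on coordinate vectors, and the last does not. The three cells with $n_\kappa=2ak$ together contribute $2-1-1=0$. The four with $n_\kappa=2k$ together contribute $2-1-2+1=0$. Thus $\lambda$ is not an eigenvalue, which proves (1).
\par
The integral in Lemma \ref{complex}(2) over one of our cells is its index divided by the product of the values of $Ns+\nu$ at its generators. Hence the table gives
$$
\Ztop{d}(s)=\frac{2-1-1}{\ell_\rho}+\frac{2-1}{\ell_\sigma}+\frac{(-2+1)a}{\ell_\rho}-\frac{b-a}{\ell_\rho\ell_\sigma}
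=\frac{\ell_\rho-a\ell_\sigma-(b-a)}{\ell_\rho\ell_\sigma}.
$$
Together with (\ref{difference}), this proves (2).
\par
We turn to (3). For $p\nmid d$ the character $\omega$ factors through $\FF_q^\times$, and we may use Lemma \ref{padic}. Let $\eta$ be the quadratic character of $\FF_q^\times$, and put $\theta=\omega\eta$. Since $d>2$, the character $\theta$ is nontrivial. By (i) we have $\omega^k=\eta$, and hence by (ii)
\begin{equation}\label{trivial}
\theta^k\eta^\epsilon=\eta^{1+k+\epsilon}=1.
\end{equation}
Let $J=\sum_{t\in\FF_q}\eta(t)\omega(1+t)$. Up to sign this is a Jacobi sum in which $\eta$, $\omega$ and their product are nontrivial, so $|J|=\sqrt q$. For $A\in\FF_q^\times$ and $B\in\FF_q$ we have
\begin{equation}\label{jacobi}
\sum_{w\in\FF_q}\omega(Aw^2+B)=\sum_{t\in\FF_q}\eta(t)\,\omega(At+B)=J\,\eta(A)\,\theta(B).
\end{equation}
(For $B\neq0$ replace $t$ by $Bt/A$; for $B=0$ both sides vanish.)
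\par
Every lattice point in a resonant cell lies over one of the cones (\ref{five}) and has $Z$ even. Thus in Lemma \ref{padic} it suffices to sum over those $v$ with $(X,Y,Z)$ in one of the five cones, $Z=2i$, and $W\geq(k-\epsilon)i$. For all of them $N(v)=2ki$. We first fix $(X,Y,Z)$ and sum over $W$. The least value of $W$ contributes a sum over $w\in\FF_q^\times$. Since
$$
(q-1)\sum_{W>(k-\epsilon)i}q^{-W}=q^{-(k-\epsilon)i},
$$
the larger values together supply the missing term $w=0$. So by (\ref{jacobi}),
$$
\sum_Wq^{-W}S(v)=q^{-(k-\epsilon)i}\,J\,\theta(c)\sum_{P_v=0}\eta(z)^\epsilon\,\theta(g_v),
$$
where the last sum is over points of $(\FF_q^\times)^3$.
\par
Over $C_1,\dots,C_4$ we have $g_v=z^k$, and by (\ref{trivial}) this sum just counts points. There are $(q-1)(q-2)$ of them for $C_1$, and $(q-1)^2$ for each of the others. Over $C_5$ we have $g_v=z^k(1+y/z)$, and each nonzero value of $y/z$ is taken at $q-1$ points. So the sum is
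$$
(q-1)\sum_{t\neq0}\theta(1+t)=-(q-1).
$$
Writing $m=\min(2X,aY,bZ)$, we conclude that
\begin{equation}\label{series}
\Zp_0(s,\omega)=\theta(c)\,J\,\frac{q-1}{q^3}\sum_{i\geq1}\gamma_i\,q^{-(2ks+k-\epsilon+2)i}.
\end{equation}
Here $\gamma_i$ is the sum of $q^{m-X-Y}$ over the lattice points of the five cones with $Z=2i$, counted with the respective weights $q-2$, $q-1$, $q-1$, $q-1$, $-1$.
\par
We now evaluate $\gamma_i$, putting $r=q^{a-2}$. The cone $C_5$ contains the single point $(ai,2i,2i)$, which contributes $-r^i$. The cone $C_4$ contains the points $(aj,2j,2i)$ with $i<j<bi/a$, each contributing $(q-1)r^j$. In $C_3$ we have $X=bi$ and $Y>2bi/a$, for a total of $q^{bi-\lfloor2bi/a\rfloor}$. The cones $C_1$ and $C_2$ contain points with $Z=2i$ only when $a\mid i$, and then they contribute $(q-2)q^{bi-2bi/a}$ and $q^{bi-2bi/a}$. In all cases, therefore,
\begin{equation}\label{gamma}
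\gamma_i=q^{bi+1-\lceil2bi/a\rceil}+(q-1)\sum_{i<j<bi/a}r^j-r^i.
\end{equation}
The first term exceeds $r^{bi/a}$, and hence
\begin{equation}\label{positive}
\gamma_i>0\qquad\text{for all }i\geq1.
\end{equation}
\par
Summing the geometric progression in (\ref{gamma}) gives $\gamma_i=\alpha_ir^{bi/a}-\beta r^i$, where
$$
\alpha_i=q^{1+2bi/a-\lceil2bi/a\rceil}+\frac{q-1}{r-1}\,r^{\lceil bi/a\rceil-bi/a},
\qquad
\beta=1+\frac{(q-1)r}{r-1}.
$$
These numbers are positive, and $\alpha_i$ depends only on $i$ modulo $a$. Thus (\ref{series}) becomes
\begin{equation}\label{closed}
\Zp_0(s,\omega)=\theta(c)\,J\,\frac{q-1}{q^3}
\left(\frac{\sum_{i=1}^a\alpha_i\,q^{-i\ell_\rho/a}}{1-q^{-\ell_\rho}}-\frac{\beta\,q^{-\ell_\sigma}}{1-q^{-\ell_\sigma}}\right).
\end{equation}
At the zero of $\ell_\rho$ the first fraction has a pole, and the second is finite by (\ref{difference}). At the zero of $\ell_\sigma$ the roles are reversed. This proves (3) for $\Zp_0$.
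\par
For large $p$, the reduction of the surface $f=0$ is smooth away from the origin. A nonzero residue class in $R^3$ therefore contributes a constant to $\Zp$ if the reduction of $f$ is nonzero there. Otherwise $f$ is a coordinate on the class and the contribution is zero. So $\Zp-\Zp_0$ is constant, and the proof is complete.
\end{proof}

To illustrate the theorem, take $d=22$ and $(a,b,k,\epsilon)=(3,5,11,0)$. With $c=1$ we obtain the polynomial
$$
f=(x^2+y^3+z^5)^2+z^{11}+yz^{10}+y^{12}
$$
of the opening paragraphs. We must check that this value of $c$ is allowed. By the proof of Lemma \ref{isolated}, a singular point other than the origin would have $g\neq0$. Then $P\neq0$, and $\partial f/\partial x=4xP$ forces $x=0$. The nonzero roots of $f(0,y,0)$ and $f(0,0,z)$ are simple, so $yz\neq0$. The equations $zf_z=0$ and $5yf_y+3zf_z-30f=0$ now read
\begin{align}
10y^3&=-z^5(10+11z+10y),\label{e1}\\
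30y^{12}&=-z^{10}(3z+5y).\label{e2}
\end{align}
Using them to eliminate $y^3$ and $y^{12}$ from $f=0$, we find
\begin{equation}\label{e3}
3(11z+10y)^2=-10(27z+25y).
\end{equation}
Extend the $5$-adic valuation to $\CC$, and let $\mu$ and $\mu'$ be the valuations of $y$ and $z$. Suppose first that $\mu'<\mu+1$. Then (\ref{e3}) gives $\mu'=1$, and (\ref{e2}) gives $\mu=5/6$. The left side of (\ref{e1}) then has valuation $7/2$, while the right side has valuation at least $6$. Suppose instead that $\mu'\geq\mu+1$. Then (\ref{e2}) gives $1+12\mu\geq11(\mu+1)$, so that $\mu\geq10$. The two sides of (\ref{e1}) then have the unequal valuations $1+3\mu$ and $1+5\mu'$. Hence there is no such singular point.
\par
For this surface $\ell_\rho=66s+34$ and $\ell_\sigma=22s+12$. With $V=q^{-22s-11}$, formula (\ref{closed}) simplifies to
$$
\Zp_0(s,\omega)=J\,\frac{(q-1)^2}{q^4}\cdot\frac{V(1+V)^2}{(1-q^{-1}V)(1-q^{-1}V^3)}.
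$$
Applying Lemma \ref{complex}(1) to all the cells, resonant or not, one finds that the characteristic polynomial of the monodromy is
$$
(t+1)\,\varphi_{60}(t)\,\frac{(t^{33}-1)(t^{120}-1)^2}{t^{24}-1},
$$
where $\varphi_{60}$ is the cyclotomic polynomial. So the order of every eigenvalue divides $33$ or $120$. The poles $-6/11$ and $-17/33$ do exponentiate to eigenvalues, as the monodromy conjecture requires.
\par
The smallest order covered by the theorem is $d=4$. Here we may take
$$
f=z(x^2+y^3+z^5)^2+c\,(z^{14}+yz^{13}+y^{15}),
$$
for which
$$
\Ztop{4}(s)=-\frac1{14(2s+1)(21s+10)}.
$$


\section{Higher dimensions}\label{higher}

Regarding $f$ as a polynomial in more variables changes neither its eigenvalues nor the poles of its zeta functions. So both forms of the conjecture fail for every $n\geq3$. For the $p$-adic form we can also keep the singularity isolated. Let $f$ be as in Theorem \ref{mainthm}, choose a prime $h$ not dividing $2k$, and put
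$$
f_n=f(x,y,z)+u_1^h+\dots+u_{n-3}^h.
$$

\begin{theorem}\label{alldim}
The hypersurface $f_n=0$ is singular only at the origin, and none of its monodromy eigenvalues has order divisible by $d$. If $p$ is sufficiently large, then for every character $\omega$ of order $d$ the functions $\Zp_0(s,\omega)$ and $\Zp(s,\omega)$ of $f_n$ have a pole.
\end{theorem}

\begin{proof}
The first statement is clear. By the Sebastiani--Thom theorem \cite{ST}, each eigenvalue of $f_n$ at the origin is the product of an eigenvalue of $f$ and an $h$th root of unity. Since $h$ is prime to $d$, its order is not divisible by $d$.
\par
Let $\psi$ be an additive character of $K$ which is trivial on $R$ but not on $\varpi^{-1}R$. For a polynomial $G$, let $E_G(t)$ be the integral of $\psi(tG)$ over the points with all coordinates in $\varpi R$. Let $c_l(G)$ be the coefficient of $q^{-ls}$ in the series $\Zp_0(s,\omega)$ of $G$. The integral of $\omega^{-1}(t)\psi(ty)$ over $t\in R^\times$ vanishes unless $\ord y=-1$. In that case it equals $\Gamma\,\omega(\ac y)$, where $\Gamma$ is a nonzero constant (a normalized Gauss sum). Hence
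$$
\int_{R^\times}\omega^{-1}(t)\,E_G(t\varpi^{-l-1})\,|dt|=\Gamma\,c_l(G).
$$
Now $E_{f_n}=E_f\cdot(E_{u^h})^{n-3}$. Suppose that $p\neq h$ and $h\nmid l$, and consider the integral $E_{u^h}(t\varpi^{-l-1})$. A shell $\ord u=j$ with $hj\leq l-1$ contributes zero, and there is no shell with $hj=l$. On the remaining ball the integrand is $1$. So the integral equals $q^{-\lceil(l+1)/h\rceil}$, independently of $t$, and
$$
c_l(f_n)=q^{-(n-3)\lceil(l+1)/h\rceil}\,c_l(f)\qquad\text{whenever }h\nmid l.
$$
By (\ref{series}) and (\ref{positive}), this is nonzero for $l=2ki$ with $h\nmid i$. Thus $\Zp_0(s,\omega)$ is a power series in $q^{-s}$ which is rational but not a polynomial, and so it has a pole. As before, $\Zp-\Zp_0$ is constant.
\end{proof}

Our construction depends on $\omega\eta$ being nontrivial and on the parity conditions (i) and (ii). It does not decide whether the conjecture holds for surfaces when $d=2$ or when $d$ is odd.


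\begin{thebibliography}{99}

\bibitem{AC}
N.~A'Campo, {\em La fonction z\^eta d'une monodromie}, Comment. Math. Helv. {\bf 50} (1975), 233--248.

\bibitem{AGGL}
E.~Artal Bartolo, P.~D. Gonz\'alez P\'erez, M.~Gonz\'alez Villa and E.~Le\'on Cardenal, {\em Denef--Loeser zeta functions of suspensions and L\^e--Yomdin singularities}, arXiv:2604.24523 (2026).

\bibitem{CIL}
W.~Castryck, D.~Ibadula and A.~Lemahieu, {\em The holomorphy conjecture for nondegenerate surface singularities}, Nagoya Math. J. {\bf 227} (2017), 160--188.

\bibitem{D1}
J.~Denef, {\em Report on Igusa's local zeta function}, S\'eminaire Bourbaki 741, Ast\'erisque {\bf 201--203} (1991), 359--386.

\bibitem{D2}
J.~Denef, {\em Degree of local zeta functions and monodromy}, Compositio Math. {\bf 89} (1993), 207--216.

\bibitem{DH}
J.~Denef and K.~Hoornaert, {\em Newton polyhedra and Igusa's local zeta function}, J. Number Theory {\bf 89} (2001), 31--64.

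\bibitem{DL}
J.~Denef and F.~Loeser, {\em Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. {\bf 5} (1992), 705--720.

\bibitem{DV}
J.~Denef and W.~Veys, {\em On the holomorphy conjecture for Igusa's local zeta function}, Proc. Amer. Math. Soc. {\bf 123} (1995), 2981--2988.

\bibitem{GT}
R.~Goldin and B.~Teissier, {\em Resolving singularities of plane analytic branches with one toric morphism}, in Resolution of Singularities, Progr. Math. {\bf 181}, Birkh\"auser, 2000, 315--340.

\bibitem{Kh}
A.~G. Khovanskii, {\em Newton polyhedra and toroidal varieties}, Funct. Anal. Appl. {\bf 11} (1977), 289--296.

\bibitem{LV}
A.~Lemahieu and W.~Veys, {\em Zeta functions and monodromy for surfaces that are general for a toric idealistic cluster}, Int. Math. Res. Not. (2009); arXiv:0802.2730.

\bibitem{M}
J.~Milnor, {\em Singular Points of Complex Hypersurfaces}, Ann. of Math. Studies {\bf 61}, Princeton University Press, 1968.

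\bibitem{O}
M.~Oka, {\em Principal zeta-function of non-degenerate complete intersection singularity}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 37} (1990), 11--32.

\bibitem{RV}
B.~Rodrigues and W.~Veys, {\em Holomorphy of Igusa's and topological zeta functions for homogeneous polynomials}, Pacific J. Math. {\bf 201} (2001), 429--440.

\bibitem{ST}
M.~Sebastiani and R.~Thom, {\em Un r\'esultat sur la monodromie}, Invent. Math. {\bf 13} (1971), 90--96.

\bibitem{V}
W.~Veys, {\em Holomorphy of local zeta functions for curves}, Math. Ann. {\bf 295} (1993), 635--641.

\bibitem{ZG}
W.~A. Z\'u\~niga-Galindo, {\em Local zeta functions supported on analytic submanifolds and Newton polyhedra}, Int. Math. Res. Not. (2009); arXiv:0903.2289.

\end{thebibliography}

\end{document}
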